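\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fX}{\mathfrak X}
\newcommand{\ba}{\mathbf a}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\res}{\operatorname{res}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
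\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Commuting Matrices, Perfection, and the Radical of Specht Ideals in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the ideal of polynomials in $n$ points of the plane which vanish whenever $h$ of the points coincide is generated by products of $h-1$ alternating polynomials in disjoint sets of points. This holds for all $n$ and $h$, in characteristic zero. It is a common generalization of the theorem of Li and Li, for points on a line, and of Haiman's theorem on the big diagonal, which is the case $h=2$. In particular it gives generators for the radical of every two-rowed Specht ideal in two sets of variables. The proof rests on a perfection theorem: the closure of the graph of the natural rational map from pairs of commuting matrices to the Hilbert scheme of points is normal and Cohen--Macaulay.
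\end{abstract}

\section{Introduction}
Let $R_n=\C[x_1,\ldots,x_n,y_1,\ldots,y_n]$ be the ring of polynomials in $n$ points $z_i=(x_i,y_i)$ of the plane, on which the symmetric group $\fS_n$ acts by permuting the points. For $S\subseteq[n]=\{1,\ldots,n\}$ put $\fp_S=(x_i-x_j,\ y_i-y_j\mid i,j\in S)$. The \emph{planar $h$-equals arrangement} is the locus where some $h$ of the points coincide, and its ideal is
$$I_{n,h}=\bigcap_{|S|=h}\fp_S .$$
An \emph{alternant on} $C\subseteq[n]$ is a polynomial in the points $z_i$, $i\in C$, that changes sign when two of them are exchanged. Alternants play the part that Vandermonde determinants play in ordinary Specht polynomials. If $[n]$ is split into $h-1$ blocks, then two of any $h$ points lie in the same block, so a product of alternants on the blocks belongs to $I_{n,h}$. Our main result is that no other equations are needed.

\begin{theorem}\label{thm:A}
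For all integers $2\le h\le n$, the ideal $I_{n,h}$ is generated by the products
$$\Delta_1\Delta_2\cdots\Delta_{h-1},$$
where $[n]=C_1\sqcup\cdots\sqcup C_{h-1}$, empty blocks being allowed, and $\Delta_j$ is an alternant on $C_j$.
\end{theorem}

Both ideals are defined over $\mathbb Q$, so the theorem holds over every field of characteristic zero.

Setting the $y_i$ equal to zero gives the theorem of Li and Li \cite{LL}. It says that the ordinary Specht ideal of the shape $(h-1,\ldots,h-1,s)$ is radical. The two-rowed shapes among these are the subject of Yanagawa \cite{Ya} and of McDaniel and Watanabe \cite{MW}, whose paper was our starting point. In one set of variables every Specht ideal is now known to be radical, by work of Haiman and Woo and of Murai, Ohsugi and Yanagawa; see \cite{MOY}. The elementary arguments for points on a line remove one point at a time, using that a polynomial in one variable has no more roots than its degree. This tool is lost in the plane. There the case $h=2$ is already a deep theorem, obtained by Haiman \cite[Corollary 3.8.3]{H01} in the course of proving the $n!$ conjecture. To our knowledge Theorem \ref{thm:A} was not known, for all $n$, for any $h\ge3$.

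Specht ideals in several sets of variables were recently studied by Escofet, Riener and Verdure \cite{ERV}. Their \emph{diagonal Specht ideal} $I_\lambda\subseteq R_n$ is generated by the $\lambda$-isotypic component of $R_n$. They show that its zero set consists of the configurations whose partition of multiplicities is not dominated by $\lambda$. They also show that $I_\lambda$ is radical for hooks with at most three rows, and that it is \emph{not} radical for $\lambda=(n-k,k)$ with $k\geq2$. Theorem \ref{thm:A} supplies the missing equations.

\begin{corollary}\label{cor:A}
Let $\lambda\vdash n$ have all of its rows equal, except possibly the last. For example, let $\lambda$ be any two-rowed partition. Then
$$\sqrt{I_\lambda}=\sum_{\mu\trianglelefteq\lambda}I_\mu .$$
\end{corollary}

In \cite{MW} the Specht ideals are first shown to be radical, and this is then used to show that they are perfect. Here the deduction runs the other way. The ideal $I_{n,h}$ is not itself perfect when $h<n$ \cite{ERV}, so the perfect ideal has to be found elsewhere. Let $\fC$ be the variety of pairs $(X,Y)$ of commuting $m\times m$ matrices, and let $H$ be the Hilbert scheme of $m$ points in the plane. On the open set $\fC^\circ$ of pairs having a cyclic vector there is a morphism $\pi\colon\fC^\circ\to H$, which sends a pair to the algebra $\C[X,Y]$.

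\begin{theorem}\label{thm:B}
The closure in $H\times\fC$ of the graph of $\pi$ is normal and Cohen--Macaulay, and the complement of the graph in its closure has codimension at least two.
\end{theorem}

Given $f\in I_{n,h}$, we take $m$ large and build from $f$ an $SL_m$-invariant rational function of a commuting pair and $n+1$ vectors. The vanishing of $f$ on the arrangement cancels the poles of this function. Theorem \ref{thm:B} shows that the function is polynomial in the entries of $X$ and $Y$. Classical invariant theory then expresses it through products of exactly $h-1$ determinants, and each determinant yields one alternant.

Theorem \ref{thm:B} depends on the \emph{isospectral commuting variety} $\fX$. This is the reduced variety of triples $(X,Y,z)$ in which $(X,Y)\in\fC$ and $z=(z_1,\ldots,z_m)$ lists the joint eigenvalues of the pair. Ginzburg \cite{Gi} proved that the normalization of $\fX$ is Cohen--Macaulay. Sempliner and Yang \cite{SY} recently proved that the commuting scheme is normal and Cohen--Macaulay. We need the corresponding statement for $\fX$ itself, and we include a proof.

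\begin{theorem}\label{thm:C}
The variety $\fX$ is normal, and therefore Cohen--Macaulay.
\end{theorem}

In outline, the argument is
$$\text{Theorem \ref{thm:C}}\ \xrightarrow{\ \text{sign component}\ }\ \text{Theorem \ref{thm:B}}\ \xrightarrow{\ \text{invariant theory}\ }\ \text{Theorem \ref{thm:A}}.$$
Its main outside inputs are Haiman's theorem that the isospectral Hilbert scheme is Cohen--Macaulay, Ginzburg's theorem with its character formula, and three identities for nonsymmetric Hall--Littlewood polynomials. Each is stated where it is used. In particular we do not give an independent proof of the case $h=2$. The method is special to the plane, since the first of these inputs fails in dimension three \cite{Er}. We do not treat positive characteristic, or shapes other than those of Corollary \ref{cor:A}.

Several steps have antecedents. Reading polynomials that vanish on $h$-fold diagonals as functions of ``level $h-1$'' goes back to Feigin and Stoyanovsky \cite{FS}. The fiber product in Section \ref{sec:perfect} is modeled on the McKay correspondence \cite{BKR,H02}. The leading terms in Section \ref{sec:walks} are an algebraic analogue of the pavings of affine Springer fibers in \cite{GKM}, which were connected with Haiman's ideals in \cite{Ki,CM}.

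Section \ref{sec:specht} introduces planar Specht ideals and draws consequences from Theorem \ref{thm:A}. In Section \ref{sec:radical} we deduce Theorem \ref{thm:A} (Theorem \ref{thm:rad}) from Theorem \ref{thm:B} (Theorem \ref{thm:perfect}). In Section \ref{sec:perfect} we deduce Theorem \ref{thm:B} from Theorem \ref{thm:C}. The proof of Theorem \ref{thm:C} comes last, in Section \ref{sec:walks}.

\tableofcontents

\section{Planar Specht Polynomials, Modules, and Ideals}\label{sec:specht}
For $C\subseteq[n]$ and a set $D$ of $|C|$ monomials in $x,y$, put
$$\Delta_D(C)=\det\bigl(\mu(z_i)\bigr)_{\mu\in D,\ i\in C},$$
with $\Delta_\emptyset(\emptyset)=1$. These determinants span the alternants on $C$.

\begin{definition}
A \emph{planar Specht polynomial} of a tableau with columns $C_1,\ldots,C_s$ is a product $\Delta_{D_1}(C_1)\cdots\Delta_{D_s}(C_s)$. For $r\geq1$, let $V(n,r)$ be the span of the planar Specht polynomials of all tableaux with $n$ boxes and at most $r$ columns. The \emph{planar Specht ideal} is $\fa(n,r)=V(n,r)\cdot R_n$.
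\end{definition}

Thus $\fa(n,r)$ is a homogeneous ideal, and Theorem \ref{thm:A} asserts that $\fa(n,r)=I_{n,r+1}$.

\begin{lemma}\label{lem:isotypic}
We have $\fa(n,r)=\sum_{\mu_1\le r}I_\mu\subseteq I_{n,r+1}$.
\end{lemma}
\begin{proof}
The containment was observed in the Introduction. The space $V(n,r)$ is $\fS_n$-stable, and it is spanned by the polynomials that alternate under some Young subgroup with at most $r$ blocks. By Young's rule, an irreducible representation of shape $\mu$ contains a nonzero vector with this property if and only if $\mu_1\le r$. So $V(n,r)$ is the sum of the isotypic components with $\mu_1\le r$.
\end{proof}

\begin{example}
Let $n=4$ and $r=2$. The quadrics in $\fa(4,2)$ form a space of dimension nine. Six dimensions have shape $(2,2)$, and include $(x_1-x_2)(x_3-x_4)$. The other three have shape $(2,1,1)$, and are spanned by the determinants $\Delta_{\{1,x,y\}}(C)$ with $|C|=3$. These determinants vanish when three of the four points coincide, but they do not lie in $I_{(2,2)}$.
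\end{example}

\subsection{Consequences of Theorem \ref{thm:A}}
\begin{proof}[Proof of Corollary \ref{cor:A}]
Put $r=\lambda_1$; the case $r=n$ is trivial. For the given shape, $\mu\trianglelefteq\lambda$ holds exactly when $\mu_1\le r$. The description of the zero set in \cite{ERV} therefore gives $\sqrt{I_\lambda}=I_{n,r+1}$. Now apply Theorem \ref{thm:A} and Lemma \ref{lem:isotypic}.
\end{proof}

Li and Li derived Tur\'an's theorem from the least degree of their generators. The planar bound is as follows.

\begin{corollary}
The least degree of a nonzero element of $I_{n,r+1}$ is the sum of the first $n$ terms of the nondecreasing sequence in which each integer $d\geq 0$ appears $r(d+1)$ times.
\end{corollary}
\begin{proof}
The degree of a planar Specht polynomial is the total degree of the $n$ monomials in $D_1,\ldots,D_r$. Each monomial can be used at most $r$ times, every such selection occurs, and there are $d+1$ monomials of degree $d$.
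\end{proof}

The dual form of Theorem \ref{thm:A} extends Pogudin's embedding theorem \cite{Po}, which concerns one indeterminate and one derivation.

\begin{corollary}
Let $\C\{e_1,\ldots,e_N\}$ be the differential polynomial ring with two commuting derivations. Map it to the exterior algebra on the derivatives of symbols $\psi_{k,j}$ and $\chi_j$ by the differential homomorphism $\varphi(e_k)=\sum_{j=1}^r\psi_{k,j}\chi_j$. Then $\ker\varphi$ is the differential ideal generated by the monomials of degree $r+1$ in $e_1,\ldots,e_N$.
\end{corollary}
\begin{proof}
Both ideals are compatible with linear substitutions of the $e_k$. By polarization it is enough to compare their parts multilinear in $e_1,\ldots,e_n$. Identify $\partial^{\alpha_1}e_1\cdots\partial^{\alpha_n}e_n$ with the functional $f\mapsto(\partial_{z_1}^{\alpha_1}\cdots\partial_{z_n}^{\alpha_n}f)(0)$ in the graded dual of $R_n$. The multilinear part of the differential ideal becomes $\sum_{|S|=r+1}\fp_S^\perp=I_{n,r+1}^\perp$. Next expand the product of Taylor series $\prod_k\sum_j\psi_{k,j}(z_k)\chi_j(z_k)$ in the basis of the exterior algebra. Up to nonzero scalars, its coefficients are the products of a monomial and a planar Specht polynomial with at most $r$ columns. So the multilinear part of $\ker\varphi$ is $\fa(n,r)^\perp$.
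\end{proof}

\section{Radical of Planar Specht Ideals}\label{sec:radical}
Fix $m\geq1$, and put $M=\C^m$, $G=GL(M)$ and $\fg=\End(M)$. We regard a point of $H$ as an $m$-dimensional quotient algebra $B$ of $\C[x,y]$. A \emph{diagram} is a set $D=\{\mu_1,\ldots,\mu_m\}$ of monomials closed under taking divisors. Let $U_D\subseteq H$ be the open set on which $D$ is a basis of $B$. Let $A\subseteq R_m$ be the space of alternants on $[m]$, and put $\delta_D=\Delta_D([m])$. For $a\in A$ the ratio $a/\delta_D$ is symmetric, so it is a rational function on $H$.

\begin{fact}[see \cite{H98,H01}]\label{fact:hilb}
The scheme $H$ is smooth and irreducible of dimension $2m$, and the reduced algebras are dense in it. The sets $U_D$ form an affine open cover, and $\C[U_D]$ is generated by the functions $a/\delta_D$, $a\in A$. The nonvanishing locus of $\delta_{D'}/\delta_D$ in $U_D$ is $U_D\cap U_{D'}$.
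\end{fact}

Fix a diagram $D$, and write $U=U_D$, $\delta=\delta_D$ and $\fC_U=\pi^{-1}(U)$. For $(X,Y)\in\fC_U$ and $u\in M$ put
$$d(u)=\det\bigl(\mu_1(X,Y)u,\ldots,\mu_m(X,Y)u\bigr).$$
Then $d(u)\ne0$ exactly when $u$ is cyclic. The triples $(X,Y,u)$ with $d(u)\neq0$ form an open subset of $\fC_U\times M$ which is isomorphic to $U\times G$ and maps onto $\fC_U$. Hence $\fC_U$ is smooth and irreducible of dimension $m^2+m$, and the pairs with $\pi(X,Y)$ reduced are dense in it.

On the chart $U$, Theorem \ref{thm:B} takes the following form.

\begin{theorem}\label{thm:perfect}
Let $\Gamma\subseteq U\times\fg^2$ be the closure of the graph of $\pi\colon\fC_U\to U$. The ideal of $\Gamma$ in $\C[U]\otimes\C[\fg^2]$ is perfect, and the complement of the graph has codimension at least two in $\Gamma$. Consequently $\Gamma$ is normal, and the map
\begin{equation}\label{eq:onto}
\C[U]\otimes\C[\fg^2]\longrightarrow\C[\fC_U]
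\end{equation}
to the ring of regular functions on $\fC_U$ is surjective.
\end{theorem}

We postpone the proof to Section \ref{sec:perfect}, and first use it to obtain Theorem \ref{thm:A}, which we restate.

\begin{theorem}\label{thm:rad}
For $1\le r<n$ we have $\fa(n,r)=I_{n,r+1}$. In particular $\fa(n,r)$ is radical.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:A} or Theorem \ref{thm:rad}}
Let $f\in I_{n,r+1}$ be homogeneous. Choose $k>\max(n,\deg f)$, put $m=k^2$, and take the square diagram $D=\{x^iy^j\mid 0\le i,j<k\}$. For $B\in U$, let $c\colon B\to\C$ be the coefficient of $x^{k-1}y^{k-1}$ in the basis $D$. Since $R_n=\C[x,y]^{\otimes n}$ maps onto $B^{\otimes n}$, we can define a multilinear form on $B$ by
$$\Lambda_B(b_1,\ldots,b_n)=c^{\otimes n}\bigl(f\cdot(b_1\otimes\cdots\otimes b_n)\bigr).$$
Its coefficients in the basis $D$ are regular functions on $U$.

Let $(X,Y)\in\fC_U$ and $B=\pi(X,Y)$. If $u$ is cyclic and $v\in M$, write $v/u$ for the unique element of $B$ that carries $u$ to $v$. Define a rational function on $\fC_U\times M^{n+1}$ by
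\begin{equation}\label{eq:Theta}
\Theta(X,Y;u,v_1,\ldots,v_n)=d(u)^r\,\Lambda_B(v_1/u,\ldots,v_n/u).
\end{equation}
It is invariant under $SL(M)$, linear in each $v_j$, and homogeneous of degree $rm-n$ in $u$.

\begin{lemma}\label{lem:regular}
The function $\Theta$ is regular on $\fC_U\times M^{n+1}$.
\end{lemma}
\begin{proof}
By Cramer's rule, $\Theta'=d(u)^{n-r}\Theta$ is regular. Suppose that $B$ is reduced, with points $\zeta_1,\ldots,\zeta_m$. Then $c(b)=\sum_ic_i\,b(\zeta_i)$ for some scalars $c_i$. Take coordinates $u_i$ and $v_{j,i}$ in a common eigenbasis of $X$ and $Y$. Then $d(u)$ is a constant multiple of $u_1\cdots u_m$, and $v_j/u$ has the value $v_{j,i}/u_i$ at $\zeta_i$. So $\Theta$ is a constant multiple of
$$(u_1\cdots u_m)^r\sum_{w\in[m]^n}f(\zeta_{w_1},\ldots,\zeta_{w_n})\prod_{j=1}^n\frac{c_{w_j}v_{j,w_j}}{u_{w_j}}.$$
Because $f\in I_{n,r+1}$, a word $w$ contributes only if no letter occurs in it more than $r$ times. Hence $\Theta$ is a polynomial in the vectors for every such pair $(X,Y)$.

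Near an arbitrary point of $\fC_U$, choose a fixed basis of $M$ whose first vector is cyclic. As a polynomial in the first coordinate of $u$, the form $d(u)$ then has invertible leading coefficient. So we may divide $\Theta'$ by $d(u)^{n-r}$ with remainder. The remainder vanishes over the dense set where $B$ is reduced, and is therefore zero.
\end{proof}

By a \emph{bracket} we mean a determinant of $m$ vectors, each obtained by applying a word in $X$ and $Y$ to one of $u,v_1,\ldots,v_n$.

\begin{lemma}\label{lem:brackets}
For each fixed $(X,Y)\in\fC_U$, the polynomial $\Theta$ is a linear combination of products of $r$ brackets, each $v_j$ occurring exactly once in each product.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:regular} and the surjectivity of \eqref{eq:onto}, we can lift $\Theta$ to an element of $\C[U]\otimes\C[\fg^2\times M^{n+1}]$ with the same degrees in the vectors. The group $SL(M)$ is reductive and acts trivially on $\C[U]$, so the lift can be chosen invariant. The first fundamental theorem of invariant theory says that $\C[\fg^2\times M^{n+1}]^{SL(M)}$ is generated by brackets and traces of words in $X,Y$. (This is Weyl's theorem for $SL(M)$, applied with $\fg=M\otimes M^*$; compare \cite{Pr}.) The total degree of $\Theta$ in the vectors is $rm$, so every term has exactly $r$ brackets. Once $(X,Y)$ is fixed, the traces and the functions on $U$ become scalars.
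\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rad}]
By Lemma \ref{lem:isotypic} it remains to show that $f\in\fa(n,r)$. Take the monomial complete intersection $B=\C[x,y]/(x^k,y^k)\in U$. Identify $M$ with $B$ through the basis $D$, let $X,Y$ be multiplication by $x,y$, and let $u=1$. Then $d(u)=1$ and $v/u=v$, so $\Theta=\Lambda_B(v_1,\ldots,v_n)$.

The pairing $c(bb')$ on $B$ is nondegenerate. Hence every multilinear form in $s$ elements of $B$ can be written as $c^{\otimes s}(g\cdot(b_1\otimes\cdots\otimes b_s))$ for a unique $g\in B^{\otimes s}$, which we say \emph{represents} the form. The form $\Lambda_B$ is represented by the image of $f$.

Consider a bracket involving the vectors $v_j$ for $j\in C=\{j_1,\ldots,j_s\}$. Up to sign it is
$$\det(g_1,\ldots,g_{m-s},\ \nu_1v_{j_1},\ldots,\nu_sv_{j_s})$$
for some monomials $g_i$ and $\nu_i$. The form $\det(g_1,\ldots,g_{m-s},b_1,\ldots,b_s)$ is alternating in the $b_i$. So it is represented by an alternating tensor, which lifts to an alternant $\Delta$ on $C$. The bracket is then represented by $\nu_1(z_{j_1})\cdots\nu_s(z_{j_s})\Delta$.

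In each product of Lemma \ref{lem:brackets} the $r$ sets $C$ partition $[n]$, so the product is represented by an element of $\fa(n,r)$. Therefore
$$f\in\fa(n,r)+(x_1^k,y_1^k,\ldots,x_n^k,y_n^k).$$
Both ideals are homogeneous and $\deg f<k$. Hence $f\in\fa(n,r)$.
\end{proof}

\section{Perfection of the Graph Ideal}\label{sec:perfect}
In this section we assume Theorem \ref{thm:C}. The plan is to find $\C[\Gamma]$ as a direct summand of a larger ring which is Cohen--Macaulay for reasons of dimension. We use two known results. An algebra $B\in H$ is \emph{curvilinear} if each of its local rings has embedding dimension at most one.

\begin{fact}[Haiman, {\cite[Theorem 3.1]{H01}}]\label{fact:haiman}
The isospectral Hilbert scheme is Cohen--Macaulay. Over the chart $U$ this says that the ring $P=R_m[\,a/\delta\mid a\in A\,]$ is Cohen--Macaulay.
\end{fact}

\begin{fact}[Brian\c{c}on \cite{Br}, Baranovsky \cite{Ba}]\label{fact:punctual}
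The quotients of $\C[x,y]$ of length $e$ supported at the origin form an irreducible variety of dimension $e-1$. The pairs of commuting nilpotent $e\times e$ matrices form an irreducible variety of dimension $e^2-1$.
\end{fact}

The curvilinear algebras form a nonempty open subset of the first variety, and the pairs with a cyclic vector form a nonempty open subset of the second.

\subsection{Proof of Theorem \ref{thm:B} or Theorem \ref{thm:perfect}}
Let $Z\subseteq U\times\fC$ be the set of $(B,X,Y)$ such that the points of $B$ are the joint eigenvalues of $(X,Y)$, counted with multiplicity. Let $Z'\subseteq Z$ be the part where $(X,Y)$ has no cyclic vector. Let $Z''\subseteq Z'$ be the part where, in addition, $B$ is not curvilinear.

\begin{lemma}\label{lem:dim}
We have $\dim Z\le m^2+m$, $\dim Z'\le m^2+m-1$ and $\dim Z''\le m^2+m-2$.
\end{lemma}
\begin{proof}
The cycles with $s$ distinct points of multiplicities $e_1,\ldots,e_s$ form a family of dimension $2s$. Fix such a cycle. By Fact \ref{fact:punctual}, the algebras with this cycle form a variety of dimension $m-s$. A commuting pair with this cycle is given by its generalized eigenspaces and a commuting nilpotent pair on each of them. These pairs form a variety of dimension
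$$\Bigl(m^2-\sum e_i^2\Bigr)+\sum(e_i^2-1)=m^2-s.$$
The three numbers add up to $m^2+m$. Both varieties are irreducible. So the dimension of the first drops if $B$ is required not to be curvilinear, and that of the second drops if the pair is required to have no cyclic vector.
\end{proof}

Now form the ring
$$Q=P\otimes_{R_m}\C[\fX].$$
It is a finite module over the regular ring $S=\C[U]\otimes\C[\fg^2]$, with support in $Z$. Let $\fb\subseteq S$ be the annihilator of the element $\delta\in Q$.

\begin{lemma}\label{lem:graph}
Over $\fC^\circ$, the scheme $\operatorname{Spec}(S/\fb)$ is the graph of $\pi\colon\fC_U\to U$.
\end{lemma}
\begin{proof}
The ideal $\fb$ contains the ideal of $U\times\fC$. Let $U'$ be any chart, with determinant $\delta'$, and work over $U\times\fC_{U'}$. For $a\in A$ we have $a=(a/\delta)\,\delta$ in $P$. We also have $a=\pi^*(a/\delta')\,\delta'$ on the part of $\fX$ above $\fC_{U'}$, because this holds on the dense subset where the $z_i$ are distinct. Since $\delta'=(\delta'/\delta)\,\delta$ in $P$, the function
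\begin{equation}\label{eq:rel}
a/\delta-(\delta'/\delta)\cdot\pi^*(a/\delta')
\end{equation}
annihilates $\delta$. Here $a/\delta$ and $\delta'/\delta$ are functions on the factor $U$.

Taking $a=\delta$ shows that $\pi^*(\delta/\delta')$ is invertible on our scheme. So the part of the scheme over $\fC^\circ$ lies over $\fC_U$. Taking $U'=U$, the functions \eqref{eq:rel} generate the ideal of the graph, by Fact \ref{fact:hilb}. So that part is a closed subscheme of the graph. It contains every point of the graph at which $B$ is reduced, because $\delta$ does not vanish at the points of $\operatorname{Spec}Q$ above such a point. These points are dense and the graph is reduced, so the two schemes are equal.
\end{proof}

\begin{lemma}\label{lem:CM}
The ring $S/\fb$ is Cohen--Macaulay of pure dimension $m^2+m$.
\end{lemma}
\begin{proof}
By Fact \ref{fact:haiman} and Theorem \ref{thm:C}, the ring $P\otimes_\C\C[\fX]$ is a Cohen--Macaulay domain of dimension $m^2+3m$. The ring $Q$ is its quotient by the $2m$ elements which identify the two copies of $R_m$. Since $\dim Q\le m^2+m$ by Lemma \ref{lem:dim}, these elements are locally a regular sequence. So $Q$ is Cohen--Macaulay of pure dimension $m^2+m$.

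Let $\fS_m$ act diagonally on $Q$; this action is $S$-linear. The ring $\C[\fX]$ is generated by $R_m$ and the entries of $X$ and $Y$. Hence $P\otimes\C[\fg^2]\to Q$ is surjective, and it is equivariant for the action on $P$ alone. As $P=R_m\cdot\C[U]$, the sign component of $P$ is $A\cdot\C[U]=\delta\cdot\C[U]$. So the sign component of $Q$ is $\delta\cdot S\cong S/\fb$. It is a direct summand of the $S$-module $Q$, and therefore has depth $m^2+m$ at every closed point of its support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perfect}]
By Lemmas \ref{lem:dim} and \ref{lem:CM}, the scheme $\operatorname{Spec}(S/\fb)$ has no associated point in $Z'$. By Lemma \ref{lem:graph} it is therefore reduced and equal to $\Gamma$. Thus $\fb$ is the ideal of $\Gamma$, and it is perfect.

The complement of the graph in $\Gamma$ is $\Gamma\cap Z'$. In view of the bound on $\dim Z''$, we need only estimate its dimension where $B$ is curvilinear. Such an algebra is generated by a linear form, and after a linear change of coordinates we may assume that this form is $x$. The algebras generated by $x$ form an open subset of $H$. They are the algebras
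$$B=\C[x,y]/\bigl(\chi(x),\ y-\phi(x)\bigr)$$
with $\chi$ monic of degree $m$ and $\deg\phi<m$, and the coefficients of $\chi$ and $\phi$ are coordinates on this open set. The equations $\chi(x)=\det(x-X)$ and $Y=\phi(X)$ hold on the graph, and hence on its closure over this open set. A point of $\Gamma$ there is thus determined by $(X,\phi)\in\fg\times\C^m$. If the point lies in $Z'$, then $X$ has no cyclic vector. Such matrices have codimension three in $\fg$, so this locus has dimension at most $m^2+m-3$.

We conclude that the complement of the graph has codimension at least two. The graph is smooth, so $\Gamma$ is normal by Serre's criterion, and regular functions on the graph extend to $\Gamma$. This is the surjectivity of \eqref{eq:onto}.
\end{proof}

\section{Covariants, Walks, and Normality}\label{sec:walks}
Let $T\subseteq G$ be the diagonal torus. The variety $\fX$ is irreducible of dimension $m^2+m$, and the map
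\begin{equation}\label{eq:dominant}
G/T\times(\C^2)^m\longrightarrow\fX,\qquad(g,z)\longmapsto\bigl(g\diag(x)g^{-1},\ g\diag(y)g^{-1},\ z\bigr)
\end{equation}
is dominant; see \cite{Gi}. Let $\widetilde\fX$ be the normalization of $\fX$. We record the degree in $(X,x)$ by $q$ and the degree in $(Y,y)$ by $t$, and we write $\xi_1,\ldots,\xi_m$ for the coordinates on $T$.

\begin{fact}[Ginzburg {\cite[Theorems 1.3.4 and 1.4.1]{Gi}}, Bellamy--Ginzburg \cite{BG}]\label{fact:ginzburg}
The variety $\widetilde\fX$ is Cohen--Macaulay, and the bigraded character of $\C[\widetilde\fX]$ is
$$\frac1{(1-q)^m(1-t)^m}\sum_{\sigma\in\fS_m}\sigma\left(\prod_{i<j}\frac{1-qt\,\xi_i/\xi_j}{(1-\xi_j/\xi_i)(1-q\,\xi_i/\xi_j)(1-t\,\xi_i/\xi_j)}\right).$$
\end{fact}

Fix $\ell\geq1$ and put $V=\End(M^{\otimes\ell})=M^{\otimes\ell}\otimes(M^*)^{\otimes\ell}$. For an exponent vector $\alpha=(\alpha_1,\alpha'_1,\ldots,\alpha_\ell,\alpha'_\ell)$ write
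$$\mathbf Z^\alpha=X^{\alpha_1}Y^{\alpha'_1}\otimes\cdots\otimes X^{\alpha_\ell}Y^{\alpha'_\ell}.$$
Let $\fS_\ell$ act on $M^{\otimes\ell}$ by permuting the factors.

\begin{theorem}\label{thm:cov}
The $R_m$-module $(\C[\widetilde\fX]\otimes V)^G$ is spanned by the operators $\sigma\,\mathbf Z^\alpha$, $\sigma\in\fS_\ell$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:C}, assuming Theorem \ref{thm:cov}]
The operators $\sigma\,\mathbf Z^\alpha$ have entries in $\C[\fX]$. So the quotient $\C[\widetilde\fX]/\C[\fX]$ has no constituent in common with $V\cong V^*$, for any $\ell$. The scalar matrices act trivially on this quotient, and every irreducible representation of $PGL(M)$ occurs in $V$ for some $\ell$. Hence the quotient is zero, and Fact \ref{fact:ginzburg} applies to $\fX$.
\end{proof}

To prove Theorem \ref{thm:cov}, we find the leading terms of all covariants. They show that a covariant on $m$ points extends to $m+\ell$ points, and the extension provides a formula for it.

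\subsection{Restriction to Diagonal Matrices}
Let $V^0\subseteq V$ be the zero weight space. For $i\ne j$ let $SL_2^{ij}\subseteq G$ act on the coordinates $i,j$. Let $V^0_{ij}(k)$ be the part of $V^0$ lying in the isotypic component of the $(2k+1)$-dimensional irreducible representation of $SL_2^{ij}$. Then $V^0=\bigoplus_{k\geq0}V^0_{ij}(k)$. Define
$$N_m=\bigcap_{i<j}\ \bigoplus_{k\geq0}\fp_{\{i,j\}}^{\,k}\otimes V^0_{ij}(k)\ \subseteq\ R_m\otimes V^0 .$$

\begin{lemma}\label{lem:restrict}
Restriction to diagonal matrices is a bigraded injection $(\C[\widetilde\fX]\otimes V)^G\to N_m$.
\end{lemma}
\begin{proof}
The source of the dominant map \eqref{eq:dominant} is normal, so the map lifts to $\widetilde\fX$. A covariant pulls back to $(g,z)\mapsto g\cdot F(z)$ for some $F\in R_m\otimes V^0$, and it is determined by $F$. The coordinates of $g\cdot F(z)$ are integral over the pullback of $\C[\fX]$.

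Fix $i<j$, and let $F_k$ be the component of $F$ in $R_m\otimes V^0_{ij}(k)$. Substitute $z_i=z_j+\tau\zeta$ and $g=1+\tau^{-1}E_{ij}$, where $\tau$ and the two coordinates of $\zeta$ are new variables and $E_{ij}$ is a matrix unit. The entries of $g\diag(x)g^{-1}$ and $g\diag(y)g^{-1}$ have no pole at $\tau=0$. By integrality, neither has $g\cdot F(z)$. Its component in the $(2k+1)$-dimensional isotypic part, of highest $SL_2^{ij}$-weight, is $\tau^{-k}E_{ij}^kF_k/k!$. As $E_{ij}^k$ is injective on $V^0_{ij}(k)$, we find that $\tau^k$ divides $F_k$. This says that the coefficients of $F_k$ lie in $\fp_{\{i,j\}}^{\,k}$.
\end{proof}

\subsection{Walks and Leading Terms}
For a word $w\in[m]^\ell$ let $e_w$ be the corresponding basis vector of $M^{\otimes\ell}$. The tensors $e_v\otimes e_w^*$, with $v$ a rearrangement of $w$, form a basis of $V^0$. So $R_m\otimes V^0$ is a free $\C[x_1,\ldots,x_m]$-module on the \emph{monomials}
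$$\omega=y^{\ba}\,e_v\otimes e_w^*,\qquad\ba\in\N^m.$$
Fix distinct real numbers $\theta_1,\ldots,\theta_m\in(0,1)$, and let $\epsilon_1,\ldots,\epsilon_m$ be the unit vectors of $\mathbb R^m$. To $\omega$ we attach the closed walk $p(0),p(1),\ldots,p(2\ell)=p(0)$ which starts at $p(0)=\ba+\theta$ and has the steps
$$\epsilon_{v_1},\ \ldots,\ \epsilon_{v_\ell},\ -\epsilon_{w_1},\ \ldots,\ -\epsilon_{w_\ell}.$$
The \emph{energy} of $\omega$ is $\sum_{c=0}^{2\ell-1}\|p(c)\|^2$. For $F\in R_m\otimes V^0$, let $\ini(F)$ be the sum of its terms of greatest energy. Let $\kappa_{ij}(\omega)$ be the number of steps at which $p_i-p_j$ passes from negative to positive. As the walk is closed, $\kappa_{ij}=\kappa_{ji}$. Put
$$\Pi_\omega=\prod_{i<j}(x_i-x_j)^{\kappa_{ij}(\omega)} .$$

\begin{proposition}\label{prop:leading}
The forms $\ini(F)$, $F\in N_m$, are exactly the sums $\sum c_\omega(x)\,\omega$ of terms of a single energy in which each $c_\omega$ is divisible by $\Pi_\omega$.
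\end{proposition}

The proof takes three lemmas. The first is the case of two points. Fix $\rho\geq1$, and let $W^0=\bigoplus_kW^0(k)$ be the zero weight space of the $SL_2$-module $(\C^2)^{\otimes2\rho}$, decomposed as above. For an indeterminate $\eta$ and an integer $s\geq0$ put
$$L_s=\bigoplus_{k\geq0}\,(\eta-1)^{\max(k-s,\,0)}\,\C[\eta^{\pm1}]\otimes W^0(k).$$
Let $\mathbf e_{1},\mathbf e_{-1}$ be the weight basis of $\C^2$, and fix $\gamma\in\mathbb R\setminus\Z$. Identify the basis element $\eta^b\,\mathbf e_{i_1}\otimes\cdots\otimes\mathbf e_{i_{2\rho}}$ of $\C[\eta^{\pm1}]\otimes W^0$ with the sequence $J=(J_c)_{c\in\Z}$ of period $2\rho$ given by $J_0=\gamma+2b$ and $J_c=J_{c-1}+i_c$. Let $2\kappa(J)$ be the number of its sign changes in one period. Write $J'<J$ if $|J'_c|\le|J_c|$ for all $c$, with at least one strict inequality.

\begin{lemma}\label{lem:two}
The space $\C[\eta^{\pm1}]\otimes W^0$ has a basis of elements
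$$\beta_J=J+(\text{a linear combination of sequences }J'<J)$$
such that, for every $s\geq0$, the subspace $L_s$ is spanned by the $\beta_J$ with $\kappa(J)\le s$.
\end{lemma}
\begin{proof}
Call $\lfloor|J_c|\rfloor$ the \emph{height} at $c$. A step is \emph{outward} if it raises the height by one, \emph{inward} if it lowers it by one, and a \emph{crossing} otherwise. The crossings are the sign changes, and they occur at height zero. Pair each outward step with the first later step that restores the height. This is a periodic matching of the outward steps with the inward steps, nested like parentheses. The two steps of a pair are less than a period apart, and no crossing lies between them.

To \emph{reverse} a pair is to change the signs of its two steps, in every period, leaving $J_c$ unchanged at the positions not between them. At each position between them, $J_c$ is replaced by $J_c-2\operatorname{sign}(J_c)$. A position $c$ lies inside at most $\lfloor|J_c|\rfloor$ pairs. If $g>0$ of these are reversed, the new absolute value is $\bigl||J_c|-2g\bigr|<|J_c|$. So reversing a nonempty set of pairs produces a sequence $J'<J$.

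Let $\beta_J$ be the sum of the sequences obtained by reversing each subset of the pairs, with the sign $(-1)^{\text{size of the subset}}$. Each $J$ has only finitely many predecessors, so the $\beta_J$ form a basis. Up to a power of $\eta$ and the order of the factors, $\beta_J$ is the tensor product of $2\kappa(J)$ basis vectors, one for each crossing, and of one tensor
$$\mathbf e_i\otimes\mathbf e_{-i}-\eta^{e}\,\mathbf e_{-i}\otimes\mathbf e_i,\qquad e\in\{0,1,-1\},$$
for each pair. Such a tensor is an $SL_2$-invariant plus a multiple of $\eta-1$. Expand the product. A term with $j$ factors $\eta-1$ has all but $2\kappa(J)+2j$ of its tensor positions filled by invariants, so it involves only the $W^0(k)$ with $k\le\kappa(J)+j$. Hence $\beta_J\in L_s$ whenever $\kappa(J)\le s$.

It remains to compare codimensions. The sum $\sum_{k\geq j}\dim W^0(k)$ is the dimension $\binom{2\rho}{\rho-j}$ of the weight $2j$ subspace of $(\C^2)^{\otimes 2\rho}$. So $L_s$ has codimension $\sum_{j>s}\binom{2\rho}{\rho-j}$. On the other hand, a sequence with $\kappa(J)=j\geq1$ has $\rho-j$ inward steps in a period. Their positions determine the matching, by reading all other steps as left parentheses. So they determine the crossings, the heights, and the signs up to one global choice. The two choices give values of $J_0$ that differ by an odd integer, and only one of these lies in $\gamma+2\Z$. There are therefore at most $\binom{2\rho}{\rho-j}$ such sequences. Thus the span of the $\beta_J$ with $\kappa(J)\le s$ lies in $L_s$ and has codimension at most that of $L_s$, so it equals $L_s$.
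\end{proof}

\begin{lemma}\label{lem:lower}
If $F\in N_m$ and $c_\omega(x)\,\omega$ is a term of $\ini(F)$, then $\Pi_\omega$ divides $c_\omega$.
\end{lemma}
\begin{proof}
Write $\omega=y^\ba e_v\otimes e_w^*$, fix $i<j$, and let $s$ be the order of vanishing of $c_\omega$ along $x_i=x_j$. We must show that $\kappa_{ij}(\omega)\le s$. Suppose that the letters $i,j$ occupy $2\rho$ positions of $v$ and $w$ in all. If $\rho=0$ then $\kappa_{ij}(\omega)=0$, so assume $\rho\geq1$.

Expand $F$ in the variables $x_i-x_j$ and $x_l$, $l\ne i$. Take the coefficient of a monomial in these variables which occurs in $c_\omega$ and has exponent $s$ in $x_i-x_j$. In this coefficient keep only the terms that agree with $\omega$ in the following data: the exponents $a_l$ for $l\neq i,j$, the sum $a_i+a_j$, and the letters other than $i,j$ together with their positions. This selection commutes with $SL_2^{ij}$ and preserves divisibility by powers of $y_i-y_j$.

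Divide by $y^\ba$, put $\eta=y_i/y_j$, and identify the $2\rho$ positions with $(\C^2)^{\otimes2\rho}$; on the dual factors this changes basis vectors only by signs. By the definition of $N_m$ we obtain an element $F'\in L_s$ in which $\omega$ occurs.

Take $\gamma=p_i(0)-p_j(0)$, computed for $\omega$. The sequence $J$ of a retained monomial lists the successive values of $p_i-p_j$ along its walk, so $\kappa(J)=\kappa_{ij}$. All retained monomials have the same $p_i+p_j$ and the same $p_l$, $l\neq i,j$, at every time. So their energy is a constant plus $\frac12\sum_c(p_i(c)-p_j(c))^2$, and $J'<J$ implies that $J'$ has smaller energy than $J$.

By Lemma \ref{lem:two}, $F'$ is a combination of elements $\beta_J$ with $\kappa(J)\le s$. Its monomials of greatest energy are among these $J$. As $\omega$ is one of those monomials, $\kappa_{ij}(\omega)\le s$.
\end{proof}

For the opposite estimate we need nonsymmetric Hall--Littlewood polynomials. Below, $E_\ba$ and $E'_\ba$ are the polynomials written $E^\sigma_\ba(\xi;q^{-1})$ and $F^\sigma_\ba(\xi;q)$, with $\sigma=1$, in \cite{BHMPS}. We write $\CT$ for the constant term in $\xi$, after expansion in powers of $q$ and $t$.

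\begin{fact}[{\cite[Proposition 4.3.2, Section 4.5, Theorem 5.1.1]{BHMPS}}]\label{fact:HL}
There are Laurent polynomials $E_\ba(\xi)$ and $E'_\ba(\xi)$, $\ba\in\Z^m$, with coefficients in $\Z[q^{\pm1}]$, such that
\begin{gather}
\CT\Bigl[E_\ba(\xi)E'_{\mathbf b}(\xi^{-1})\prod_{i<j}\frac{1-\xi_i/\xi_j}{1-q\,\xi_i/\xi_j}\Bigr]=\begin{cases}1&\text{if }\ba=\mathbf b,\\0&\text{otherwise,}\end{cases}\label{eq:orth}\\
\sum_{\ba\in\N^m}t^{|\ba|}E_\ba(\xi)E'_\ba(\xi')=\frac{\prod_{i<j}(1-qt\,\xi_i\xi'_j)}{\prod_{i\le j}(1-t\,\xi_i\xi'_j)},\label{eq:cauchy}\\
\Bigl(\sum_{|I|=k}\ \prod_{i\in I}\xi_i\Bigr)E_\ba=\sum_{|I|=k}q^{\#\{i<j\ \mid\ i\in I,\ j\notin I,\ a_i=a_j\}}\,E_{\ba+\sum_{i\in I}\epsilon_i}.\label{eq:pieri}
\end{gather}
\end{fact}

\begin{lemma}\label{lem:series}
The bigraded Hilbert series of $(\C[\widetilde\fX]\otimes V)^G$ is
\begin{equation}\label{eq:series}
\frac1{(1-q)^m}\sum_{\omega=y^\ba e_v\otimes e_w^*}t^{|\ba|}\,q^{\deg\Pi_\omega}.
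\end{equation}
\end{lemma}
\begin{proof}
Relabeling the indices does not change \eqref{eq:series}, so we may assume $\theta_1<\cdots<\theta_m$. The character of $V$ is $\chi=(\sum\xi_i^{-1})^\ell(\sum\xi_i)^\ell$. By Fact \ref{fact:ginzburg} and the Weyl character formula, the Hilbert series is
$$\frac1{(1-q)^m(1-t)^m}\CT\Bigl[\chi\prod_{i<j}\frac{(1-\xi_i/\xi_j)(1-qt\,\xi_i/\xi_j)}{(1-q\,\xi_i/\xi_j)(1-t\,\xi_i/\xi_j)}\Bigr].$$
Use \eqref{eq:cauchy} with $\xi'=\xi^{-1}$, and then \eqref{eq:orth}. The series becomes
$$\frac1{(1-q)^m}\sum_{\ba\in\N^m}t^{|\ba|}\cdot\bigl(\text{coefficient of }E_\ba\text{ in }\chi E_\ba\bigr).$$
The cases $k=1$, $m-1$ and $m$ of \eqref{eq:pieri} give
$$\Bigl(\sum_i\xi_i\Bigr)E_\ba=\sum_iq^{\#\{j>i\,\mid\, a_j=a_i\}}E_{\ba+\epsilon_i},\qquad
\Bigl(\sum_j\xi_j^{-1}\Bigr)E_\ba=\sum_jq^{\#\{i<j\,\mid\, a_i=a_j\}}E_{\ba-\epsilon_j}.$$
In both formulas the exponent counts the pairs $i<j$ for which the step from $p=\ba+\theta$ takes $p_i-p_j$ from negative to positive. So the coefficient of $E_\ba$ in $\chi E_\ba$ is the sum of $q^{\deg\Pi_\omega}$ over the monomials $\omega$ with exponent $\ba$.
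\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:leading}]
Filter each bidegree of $N_m$ by energy. By Lemma \ref{lem:lower}, the associated graded space embeds in $\bigoplus_\omega\C[x]\,\Pi_\omega\,\omega$, whose Hilbert series is \eqref{eq:series}. By Lemmas \ref{lem:restrict} and \ref{lem:series}, the Hilbert series of $N_m$ is coefficientwise at least \eqref{eq:series}. So the embedding is onto.
\end{proof}

\begin{example}
Let $m=2$ and $\ell=1$. Then $N_2$ consists of the diagonal matrices whose two entries are congruent modulo $\fp_{\{1,2\}}$. In each $y$-degree exactly one walk crosses the line $p_1=p_2$. Accordingly $(R_2\otimes V^0)/N_2\cong R_2/\fp_{\{1,2\}}$ has one copy of $\C[x_1,x_2]/(x_1-x_2)$ in each $y$-degree.
\end{example}

\subsection{Proof of Theorem \ref{thm:cov}}
We now let $m$ vary, keeping $\ell$ fixed. For $m'>m$ and $F\in N_{m'}$, let $F|_m$ be the block of $F$ whose rows and columns are indexed by words in $[m]$. Passing to this block commutes with $GL_m$. So the coefficient in $F|_m$ of any monomial in $z_{m+1},\ldots,z_{m'}$ belongs to $N_m$. Let $\res(F)\in N_m$ be the constant coefficient.

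\begin{lemma}\label{lem:extend}
The map $\res\colon N_{m'}\to N_m$ is surjective.
\end{lemma}
\begin{proof}
We may assume $m'=m+1$. Choose $\theta_{m+1}$ smaller than $\theta_1,\ldots,\theta_m$. Regard a monomial $\omega$ for $m$ points as a monomial for $m+1$ points, with $a_{m+1}=0$. This adds the same constant to all energies. The walk takes its positive steps first and ends where it began. Hence $p_i(c)\geq p_i(0)>\theta_{m+1}=p_{m+1}(c)$ for all $i\le m$ and all $c$, and $\Pi_\omega$ is the same for $m+1$ points as for $m$ points.

By Proposition \ref{prop:leading} there is a bihomogeneous $F\in N_{m+1}$ with $\ini(F)=\Pi_\omega\,\omega$. Then $\ini(\res F)=\Pi_\omega\,\omega$ as well. The image of $\res$ is an $R_m$-submodule. So by Lemma \ref{lem:lower} we can cancel the leading form of any element of $N_m$ by an element of the image. There are finitely many monomials in each $y$-degree, and induction on the energy finishes the proof.
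\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cov}]
Let $N'$ be the $R_m$-span of the restrictions of the operators $\sigma\,\mathbf Z^\alpha$ to diagonal matrices. It is stable under right multiplication by each $\mathbf Z^\alpha$. By Lemma \ref{lem:restrict} it suffices to show that every homogeneous $F\in N_m$ lies in $N'$. We use induction on the degree.

By Lemma \ref{lem:extend}, choose a homogeneous $\widetilde F\in N_{m+\ell}$ with $\res\widetilde F=F$. Write $z=(z_1,\ldots,z_m)$ and $\zeta=(z_{m+1},\ldots,z_{m+\ell})$, and expand
$$\widetilde F|_m=\sum_\alpha\zeta^\alpha F_\alpha .$$
Here $F_0=F$. For $\alpha\neq0$ the element $F_\alpha\in N_m$ has smaller degree, so it lies in $N'$. Let $w^0$ be the word $(m+1,\ldots,m+\ell)$. Since $\widetilde F$ has weight zero, there are polynomials $g_\sigma$ with
\begin{equation}\label{eq:generic}
\widetilde F\,e_{w^0}=\sum_{\sigma\in\fS_\ell}g_\sigma(z,\zeta)\,\sigma e_{w^0}.
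\end{equation}

Fix a word $w\in[m]^\ell$ and substitute $\zeta=z_w:=(z_{w_1},\ldots,z_{w_\ell})$. For each $k$, the points with indices $w_k$ and $m+k$ now coincide. By the definition of $N_{m+\ell}$, the resulting operator $\widetilde F(z,z_w)$ is invariant under the corresponding copy of $SL_2$. In particular it commutes with the Lie algebra action of the matrix unit $E_{w_k,\,m+k}$. The product of these $\ell$ actions commutes with $\fS_\ell$ and carries $e_{w^0}$ to $e_w$. Applying it to \eqref{eq:generic} gives
$$\sum_\alpha z_w^\alpha\,F_\alpha e_w=\widetilde F(z,z_w)\,e_w=\sum_\sigma g_\sigma(z,z_w)\,\sigma e_w .$$
This holds for every $w$, and $\mathbf Z^\alpha e_w=z_w^\alpha e_w$. Writing $g_\sigma=\sum_\alpha g_{\sigma,\alpha}(z)\zeta^\alpha$, we obtain
$$F=\sum_{\sigma,\alpha}g_{\sigma,\alpha}(z)\,\sigma\,\mathbf Z^\alpha-\sum_{\alpha\ne0}F_\alpha\mathbf Z^\alpha\ \in\ N' .$$
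This proves Theorem \ref{thm:cov}, and with it Theorems \ref{thm:C}, \ref{thm:B} and \ref{thm:A}.
\end{proof}

\end{document}
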